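\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\dd{\,\mathrm d}

\title[Vlasov--Poisson with cold data]{Almost sure well-posedness of the Vlasov--Poisson system for cold and multi-fluid data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the three-dimensional Vlasov--Poisson system, attractive or repulsive, for cold and multi-fluid initial measures with random velocity fields. For Gaussian velocities of any H\"older exponent below one, there is almost surely a unique local solution. For small mass it is global with high probability, and its density decays like $t^{-3}$. Infinitely many streams cross at once, but no caustic forms: the density is H\"older continuous at every positive time. For almost every continuous velocity field, in the sense of prevalence, there is a unique global solution whatever the mass. The Coulomb kernel is not regularized and no remapping is used.
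\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{General context}
Cold plasmas and cold dark matter are described by the Vlasov--Poisson system with an initial measure $\rho_0(x)\,\delta_{v=u_0(x)}$, or with a superposition of such measures. As long as the velocities are Lipschitz, the evolution is that of a pressureless Euler--Poisson system. Baradat, Ertzbischoff and Han-Kwan \cite{BEH} have built a general Cauchy theory on this correspondence. The fluid description ends when trajectories of one fluid meet, which often happens in finite time \cite{ELT}. For smooth data the density then becomes infinite on caustics; see the review \cite{Rampf}.

The kinetic theory does not take over at that point. Global existence in dimension three, for small data \cite{BD} or large data \cite{Pf,Sch,LP}, concerns bounded distribution functions. The uniqueness criteria of \cite{Loeper,Miot,CISS} require a bounded or almost bounded density. The recent local theory of \cite{Nguyen} assumes some regularity in velocity. Global weak solutions with measure data exist in dimension one \cite{ZM}, where they need not be unique \cite{MMZ}. We know of no published global well-posedness theorem in dimension three for a cold fluid whose trajectories cross.

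Our starting point is the work of Badsi, Crouseilles and Han-Kwan \cite{BCH}. They follow multi-fluid solutions over arbitrary time intervals by regularizing the kernel and projecting on a velocity grid before each shock. The result approximates a given solution with bounded distribution function. Their proof rests on Hauray's weak-strong estimate \cite{Hauray} and is confined to dimension one. We ask instead whether multi-fluid data have \emph{exact} solutions for all times, in dimension three.

\subsection{Rough velocities and the warm approximation}
We show that they do, after an arbitrarily small random perturbation of the velocities.
\begin{itemize}
\item (H\"older velocities, Theorem \ref{thm:A}.) Let the perturbation be a Gaussian field with Hurst exponent $H\in(0,1)$. Then there is almost surely a unique local solution, with H\"older continuous density for $t>0$. For small mass it is global and dispersive with high probability, and it is then the limit of regularized approximations uniformly in time.
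\item (Continuous velocities, Theorem \ref{thm:B}.) For almost every continuous velocity field there is a unique global solution, for any mass and either sign of the force.
\end{itemize}
Fractional Gaussian velocities are classical data for pressureless flow \cite{SAF,Sinai}. The range $H<1$ is the whole H\"older range below the Lipschitz threshold of the fluid theory. Randomness is needed, since the density bound of Theorem \ref{thm:A} fails for Baire generic data of the same regularity (Proposition \ref{prop:meagre}). We do not obtain global existence for H\"older velocities with large mass, and we prove nothing about smooth velocities after their caustics form.

Under free transport, the density is the occupation density of the map $a\mapsto a+tu_0(a)$, and rough random maps have regular occupation densities \cite{GH}. The difficulty is that the true flow depends on the randomness that is supposed to regularize it. We therefore reveal the velocity one scale at a time. Averaging over the scales below $\ell$ turns the datum into a \emph{warm} one, with thermal speed $\ell^H$. Two estimates are then played against each other.
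\begin{itemize}
\item (Regularity of one level.) At time $t$, the warm density is regular below the length $t\ell^H$.
\item (Error between two levels.) The next scale is independent of the current flow, and revealing it changes the field by only $\ell^{1-\varepsilon}$.
\end{itemize}
Since $H<1$, the second quantity is much smaller than the first. This gives a H\"older bound on the density that is uniform in $\ell$.

Several ingredients come from elsewhere. Regularization by irregular paths is developed in \cite{CG,GG}, and martingales of measures with spatial independence in \cite{Kahane,SS}. Random data below a deterministic threshold are treated in \cite{Bourgain,BT}, and induction on independent frequency scales in \cite{Bringmann,DNY}. Our time compactification is a form of the pseudo-conformal transformation used in \cite{FOPW}. We compare trajectories in the supremum norm as in \cite{HJ,LaP}.

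\subsection{Organization of the paper}
Section \ref{sec:VP} fixes the class of solutions. Section \ref{sec:data} introduces the data, and Section \ref{sec:stab} contains the stability estimate. Section \ref{sec:warm} defines the warm approximation and states the main results. They are proved in Sections \ref{sec:proofA} and \ref{sec:proofB}. The appendix deals with Baire generic data.

\section{The Vlasov--Poisson system}\label{sec:VP}
On $\R^3\times\R^3$ we consider
\begin{equation}\label{VP}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=\sigma K\star\rho_f,\qquad K(x)=\frac{x}{4\pi|x|^3},
\end{equation}
where $\rho_f$ is the spatial marginal of $f$. All solutions are nonnegative measures of mass at most one. The physical mass and the sign of the force are contained in $\sigma\in\R$.

\begin{definition}[Admissible solutions]
A narrowly continuous distributional solution on $[0,T)$ is admissible if, for some $M\in L^1_{\rm loc}([0,T))$ with $M\ge1$,
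\begin{equation}\label{adm}
\rho_f(t)(B(x,r))\le M(t)\,r^3\log\log\tfrac1r\qquad(x\in\R^3,\ 0<r\le\tfrac1{16}).
\end{equation}
\end{definition}
This class contains all solutions with $\rho_f\in L^1_tL^\infty_x$.

\begin{lemma}\label{lem:kernel}
Let $g$ be a measure of mass at most one, and let $\rho=X\#g$ and $\rho'=X'\#g$ satisfy \eqref{adm} with a constant $M\ge1$. If $|X-X'|\le\delta$ and $|x-x'|\le\delta\le1/32$, then
\[
|K\star\rho(x)-K\star\rho'(x')|\le CM\delta\log\tfrac1\delta\,\log\log\tfrac1\delta .
\]
If $\rho,\rho'\le M$, the last factor can be omitted.
\end{lemma}
\begin{proof}
For $|z-z'|\le2\delta$ we have $|K(z)-K(z')|\le C(k(z)+k(z'))$, with $k(z)=\min(|z|^{-2},\delta|z|^{-3})$. Integrate against $g$ and sum over dyadic shells.
\end{proof}

The next statement is a variant of the criteria in \cite{Loeper,CISS}.

\begin{proposition}[Uniqueness]\label{prop:uniq}
An admissible solution is transported by its characteristics and is determined by its initial datum.
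\end{proposition}
\begin{proof}
The field is bounded by $C|\sigma|M(t)$, and by Lemma \ref{lem:kernel} it has an Osgood modulus with integrable constant. So characteristics are unique, and the superposition principle \cite{AB} gives the first claim. For two solutions with the same datum, let $\delta(t)$ be the supremum, up to time $t$, of the distance between the positions of characteristics with the same starting point. As long as $\delta\le1/32$, Lemma \ref{lem:kernel} gives
\[
\delta(t)\le C|\sigma|\,t\int_0^t(M+M')\,\delta\log\tfrac1\delta\log\log\tfrac1\delta\dd t'.
\]
Osgood's lemma yields $\delta=0$.
\end{proof}

To treat short and infinite time intervals together, set
\[
s=\frac t{1+t},\qquad S=\frac T{1+T}\in(0,1],\qquad Y=\frac X{1+t},\qquad \varrho(s,y)=(1+t)^3\rho_f(t,(1+t)y).
\]
By the homogeneity of $K$, the characteristic $(X,V)$ issued from $(a,v)$ satisfies
\begin{equation}\label{Y}
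Y(s)=(1-s)a+sv+\int_0^s\frac{s-\tau}{1-\tau}F(\tau,Y(\tau))\dd\tau,\qquad V=v+\int_0^sF(\tau,Y(\tau))\dd\tau,
\end{equation}
with $F=\sigma K\star\varrho$ and $\varrho(s)=Y(s)\#f_0$. Note that $0\le\frac{s-\tau}{1-\tau}\le s$.

Let $\theta\ge0$ be a smooth radial function of integral one, supported in $B(0,1/2)$. For $0<b\le1$, put $K_b=K\star b^{-3}\theta(\cdot/b)$, so that
\begin{equation}\label{Kb}
|\nabla^jK_b(x)|\le C_j(|x|+b)^{-2-j}.
\end{equation}
The system with kernel $K_b$ is denoted $(\mathrm{VP})_b$. Picard iteration in \eqref{Y} solves it uniquely on $[0,1]$ for every initial measure. If $\varrho$ has mass at most one and $\|\varrho\|_{C^\beta}\le N$, with $N\ge1$ and $0<\beta<1$, then
\begin{equation}\label{schauder}
\|K\star\varrho\|_{C^{1,\beta}}+\|K_b\star\varrho\|_{C^{1,\beta}}\le CN,\qquad \|(K-K_b)\star\varrho\|_\infty\le CNb^{1+\beta}.
\end{equation}
The first bound is Schauder's estimate. The second follows from it because $\theta$ is even.

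Finally, let $\Delta_h$, $h\in\{1,\frac12,\frac14,\dots\}$, be the Littlewood--Paley blocks. They have Schwartz kernels at scale $h$, with mean zero if $h<1$, and frequencies $|p|\le2/h$. We shall use
\begin{equation}\label{LP}
\|\phi\|_{C^\beta}\le C\sup_hh^{-\beta}\|\Delta_h\phi\|_\infty,\qquad \|\Delta_h\phi\|_\infty\le Ch^{-1}\|K_b\star\phi\|_\infty\quad(b\le h).
\end{equation}
The second bound holds because $\operatorname{div}K_b=b^{-3}\theta(\cdot/b)$ and $\hat\theta(p)\ge1/2$ for $|p|\le2$.

\section{Rough multi-fluid data}\label{sec:data}

\subsection{Definition and decomposition into scales}
Let $Q=[0,1]^3$. Fix $H\in(0,1)$ and set
\begin{equation}\label{exponents}
\nu=\frac{H(1-H)^2}{20},\qquad\gamma=H-\nu,\qquad\beta=\frac\nu5 .
\end{equation}

\begin{definition}[Rough multi-fluid data]\label{def:data}
A rough multi-fluid datum is a random measure
\[
f_0=\int_I\rho^\alpha(x)\,\delta_{v=\bar u^\alpha(x)+\xi(x)}\dd\mu(\alpha).
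\]
Here $(I,\mu)$ is a probability space, and $\rho^\alpha,\bar u^\alpha$ are deterministic and measurable in $(\alpha,x)$, with $0\le\rho^\alpha\le\mathbf 1_Q$ and $\sup_\alpha\|\bar u^\alpha\|_{C^\gamma(Q)}<\infty$. The field $\xi$ is centered, stationary and Gaussian, with a spectral density matrix $\Sigma$ such that
\[
c_0\,(1+|p|)^{-2H-5}\,p\otimes p\ \le\ \Sigma(p)\ \le\ C_0\,(1+|p|)^{-2H-3}\,\mathrm{Id}
\]
for some $c_0,C_0>0$.
\end{definition}

A single cold fluid corresponds to a one-point set $I$. The field $\xi$ may be a gradient, and its amplitude may be as small as we like. Constants below depend only on $H$, $c_0$, $C_0$ and $\sup_\alpha\|\bar u^\alpha\|_{C^\gamma}$. Put $\ell_k=2^{-k}$.

\begin{lemma}\label{lem:decomp}
The field $\xi$ has the law of a sum $\sum_{k\ge0}\xi_k$ of independent centered Gaussian fields with the following properties.
\begin{enumerate}
\item For $k\ge1$, the restrictions of $\xi_k$ to sets at mutual distances at least $\ell_k$ are independent.
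\item For $k\ge0$ and every $a$, the vector $\sum_{j>k}\xi_j(a)$ has covariance $r_k^2\,\mathrm{Id}$, where $r_k=c_1\ell_k^H$ and $c_1>0$.
\item The series converges absolutely in $C^\gamma(Q)$. If $u_k^\alpha=\bar u^\alpha+\xi_0+\dots+\xi_k$, then for large $R$ the event
\[
\Omega_R=\Big\{\sup_{k,\alpha}\|u_k^\alpha\|_{C^\gamma(Q)}\le R\Big\}
\]
has probability at least $1-e^{-cR^2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a radial $\chi\in C_c^\infty(B(0,1/2))$ with $\int|\partial_1\chi|^2=1$, and independent white noises $W_k$. For $k\ge1$ set
\[
\xi_k(a)=\kappa\,\ell_k^H\,(\nabla\chi\star W_k)(a/\ell_k).
\]
Properties (1) and (2) follow. Up to a constant factor, the spectral density of $\sum_{k\ge1}\xi_k$ is
\[
\kappa^2\,p\otimes p\sum_{k\ge1}\ell_k^{2H+5}|\hat\chi(\ell_kp)|^2\le C\kappa^2(1+|p|)^{-2H-5}\,p\otimes p .
\]
For small $\kappa$ this is at most $\Sigma$. We let $\xi_0$ be an independent stationary field whose spectral density is the difference. Its increments have variance $O(|a-a'|^{2H})$, so it lies in $C^\gamma(Q)$. For $k\ge1$, taking a maximum over $8^k$ cubes gives $\E\|\xi_k\|_{C^\gamma(Q)}\le C\sqrt k\,\ell_k^{\nu}$. Fernique's theorem, applied to the seminorm $\sum_k\|\xi_k\|_{C^\gamma(Q)}$, gives (3).
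\end{proof}

We work with this realization of $\xi$. Let $\Gamma_r$ be the centered Gaussian density with covariance $r^2\,\mathrm{Id}$, and let $\mathcal F_k$ be generated by $\xi_0,\dots,\xi_k$. The warm data
\begin{equation}\label{warm}
f_0^k(a,v)=\int_I\rho^\alpha(a)\,\Gamma_{r_k}\big(v-u_k^\alpha(a)\big)\dd\mu(\alpha)
\end{equation}
satisfy $\E[f_0^{k+1}\mid\mathcal F_k]=f_0^k$ and converge narrowly to $f_0$.

\subsection{Transport by a small field}

\begin{proposition}[Regularity of one level]\label{prop:level}
Let $Y$ solve \eqref{Y} for a field with $\int_0^s\|F\|_{C^{1,\beta}}\dd\tau\le\eta\le1/8$. For a Borel set $J\subset Q$, put $\varrho^J=Y(s)\#(\mathbf 1_{a\in J}f_0^k)$ and $\varrho=\varrho^Q$. Set
\[
\Lambda=(16Rs)^{1/(1-\gamma)},\qquad q=sr_k .
\]
On $\Omega_R$, for all $h>0$ and $y,y'\in\R^3$,
\begin{align}
\varrho(B(y,h))&\le C\max(h,\Lambda)^3,\label{coarse}\\
\|\varrho\|_\infty&\le C\max(1,\Lambda/q)^3,\label{crude}\\
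|\varrho^J(y)-\varrho^J(y')|&\le C\|\varrho\|_\infty\big(|y-y'|/q+\eta\,|y-y'|^\beta\big).\label{fine}
\end{align}
\end{proposition}
\begin{proof}
Differentiating \eqref{Y} and using $\frac{s-\tau}{1-\tau}\le s$, we find
\begin{equation}\label{flow}
\begin{gathered}
|\partial_aY-(1-s)\mathrm{Id}|\le2\eta,\qquad|\partial_vY-s\,\mathrm{Id}|\le2\eta s,\\
|\partial_vY(s,a,v)-\partial_vY(s,a,v')|\le C\eta\,s^{1+\beta}|v-v'|^\beta .
\end{gathered}
\end{equation}
Fix $\alpha$ and $w\in\R^3$, and let $\Phi(a)=Y(s,a,u_k^\alpha(a)+w)$. If $s\le1/2$ and $|a-a'|\ge\Lambda$, then
\[
|\Phi(a)-\Phi(a')|\ge\tfrac14|a-a'|-2sR|a-a'|^\gamma\ge\tfrac18|a-a'| .
\]
Hence
\begin{equation}\label{preimage}
|\Phi^{-1}(B(y,h))|\le C\max(h,\Lambda)^3 .
\end{equation}
If $s\ge1/2$ this is trivial, because $\Lambda\ge1$. Averaging in $\alpha$ and $w$ gives \eqref{coarse}.

Now fix $(\alpha,a)$. Let $\Psi(w)=Y(s,a,u_k^\alpha(a)+w/s)$ and $y_{\alpha,a}=\Psi(0)$. By \eqref{flow}, $\Psi$ is a diffeomorphism of $\R^3$ with $|D\Psi-\mathrm{Id}|\le1/4$ and $[D\Psi]_{C^\beta}\le C\eta$. We have $\varrho^J=\int_I\int_J\pi_{\alpha,a}\,\rho^\alpha(a)\dd a\dd\mu$, where
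\[
\pi_{\alpha,a}(y)=\Gamma_q(\Psi^{-1}(y))\det D\Psi^{-1}(y).
\]
Thus $\pi_{\alpha,a}(y)\le C\,\Gamma_{2q}(y-y_{\alpha,a})$ and, for $|y-y'|\le q$,
\[
|\pi_{\alpha,a}(y)-\pi_{\alpha,a}(y')|\le C\big(|y-y'|/q+\eta|y-y'|^\beta\big)\,\Gamma_{2q}(y-y_{\alpha,a}).
\]
Let $m$ be the supremum over $y$ of $q^{-3}\iint\mathbf 1_{|y_{\alpha,a}-y|\le q}\,\rho^\alpha\dd a\dd\mu$. Covering $\R^3$ by balls of radius $q$, we get
\[
\iint\Gamma_{2q}(y-y_{\alpha,a})\,\rho^\alpha\dd a\dd\mu\le Cm .
\]
By \eqref{preimage}, $m\le C\max(1,\Lambda/q)^3$, which proves \eqref{crude}. Each $\pi_{\alpha,a}$ has mass at least $c$ in $B(y_{\alpha,a},q)$, so also $m\le C\|\varrho\|_\infty$. This proves \eqref{fine} for $|y-y'|\le q$. For larger distances it follows from $0\le\varrho^J\le\varrho$.
\end{proof}

\section{Wasserstein-$\infty$ stability estimate}\label{sec:stab}
For the kernel $K_b$, only one of the two densities being compared needs to be bounded.

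\begin{lemma}\label{lem:onesided}
Let $g$ have mass at most one and $X\#g\le N$, with $N\ge1$. If $|X-X'|\le\delta\le b$, then
\[
\|K_b\star(X\#g-X'\#g)\|_\infty\le CN\delta\log(2/b).
\]
\end{lemma}
\begin{proof}
By \eqref{Kb}, $|K_b(y-X)-K_b(y-X')|\le C\delta(|y-X|+b)^{-3}$. Integrate against $g$.
\end{proof}

\begin{proposition}[Weak-strong stability]\label{prop:ws}
There are $\eta_*,b_*>0$ with the following property. Let $f$ solve \eqref{VP} on $[0,T)$, with $\|\varrho(s)\|_{C^\beta}\le N(s)$, $N\ge1$ and $|\sigma|\int_0^SN\le\eta_*$. Let $b\le b_*$, and let $g$ be any measure solution of $(\mathrm{VP})_b$ with $\mathcal W_\infty(g_0,f_0)\le b^{1+\beta}$. Then, along an optimal coupling of the data, the two families of characteristics satisfy
\[
|X-X'|\le(1+t)\,b,\qquad|V-V'|\le b\qquad(0\le t<T).
\]
\end{proposition}
\begin{proof}
Let $\delta(s)$ be the supremum of $|Y-Y'|+|V-V'|$ on the support of the coupling, up to time $s$. As long as $\delta\le b$, \eqref{Y}, \eqref{schauder} and Lemma \ref{lem:onesided} give
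\[
\delta(s)\le Cb^{1+\beta}+C|\sigma|\int_0^sN\,\big(b^{1+\beta}+\delta\log(2/b)\big)\dd\tau .
\]
So $\delta\le Cb^{1+\beta}(2/b)^{C\eta_*}$. This is less than $b$ if $C\eta_*\le\beta/2$ and $b$ is small.
\end{proof}

For example, $g_0$ may be a sum of point masses, or the projection of $f_0$ on a velocity grid as in \cite{BCH}.

\section{The warm approximation}\label{sec:warm}

\subsection{Approximate solutions}
Let $b_k=\ell_k^{1-\beta/2}$, so that
\begin{equation}\label{bk}
b_k^{1+\beta}\le\ell_k\le b_k,\qquad\log(2/b_k)\le k+1 .
\end{equation}
We solve $(\mathrm{VP})_{b_k}$ with datum $f_0^k$. We denote by $Y_k$ its flow \eqref{Y}, and set
\[
\varrho_k^J(s)=Y_k(s)\#(\mathbf 1_{a\in J}f_0^k),\qquad\varrho_k=\varrho_k^Q,\qquad F_k=\sigma K_{b_k}\star\varrho_k .
\]
These objects are $\mathcal F_k$-measurable. Fix $A\ge1$ and a large $R$, put $N(s)=As^{-1/2}$, and assume
\begin{equation}\label{small}
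|\sigma|AS^{1/2}\le R^{-2}.
\end{equation}
We want to show that all the events
\[
\mathcal G_k=\big\{\|\varrho_k(s)\|_{C^\beta}\le N(s)\text{ for }0<s\le S\big\}\in\mathcal F_k
\]
occur. On $\mathcal G_k$, \eqref{schauder} and \eqref{small} give
\begin{equation}\label{Fk}
\int_0^S\|F_k(\tau)\|_{C^{1,\beta}}\,(1-\tau)^{-1/2}\dd\tau\le CR^{-2}.
\end{equation}

\subsection{Revealing one scale}
For a dyadic cube $J\subset Q$ of side at least $\ell_k$, define
\[
Z_k^J(s,y)=\int_{J\times\R^3}K_{b_k}\big(y-Y_k(s,a,v)\big)\,(f_0^{k+1}-f_0^k)(a,v)\dd a\dd v .
\]
Let $\mathcal B_k$ be the event that $|Z_k^J(s,y)|>R(k+1)\ell_kN(s)$ for some such $J$, some $s\in(0,S]$ and some $y\in\R^3$.

\begin{proposition}[Error between two levels]\label{prop:mart}
For $R$ large, independently of $A$ and $k$,
\[
\P(\Omega_R\cap\mathcal G_k\cap\mathcal B_k)\le e^{-cR(k+1)}.
\]
\end{proposition}
\begin{proof}
Write $\ell=\ell_k$ and $b=b_k$. Fix $(J,s,y)$ and condition on $\mathcal F_k$, on the event $\mathcal G_k$. Divide $J$ into dyadic cubes $D$ of side $\ell_{k+1}$, and set
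\[
U_D=\int_{D\times\R^3}K_b(y-Y_k(s,a,v))\,f_0^{k+1}\dd a\dd v .
\]
Then $Z_k^J=\sum_D(U_D-\E[U_D\mid\mathcal F_k])$. By Lemma \ref{lem:decomp}(1), the cubes fall into eight parity classes, and within each class the $U_D$ are conditionally independent. Each cube carries mass at most $\ell^3$, so $|U_D|\le C\ell^3b^{-2}\le C\ell$. By the Cauchy--Schwarz inequality and the martingale property,
\[
\sum_D\E\big[|U_D|^2\mid\mathcal F_k\big]\le\ell^3\,\big(|K_b|^2\star\varrho_k(s)\big)(y)\le CN(s)\,\ell^3b^{-1}\le CN(s)\,\ell^2 .
\]
Since $N\ge1$, Bernstein's inequality gives
\begin{equation}\label{bernstein}
\P\big(\mathcal G_k\cap\{|Z_k^J(s,y)|>x\,\ell N(s)\}\big)\le Ce^{-cx}\qquad(x\ge1).
\end{equation}

It remains to take the supremum in $(s,y)$. When $s$ is replaced by $s'$, the kernel $(s-\tau)_+/(1-\tau)$ changes by at most $|s-s'|^{1/2}(1-\tau)^{-1/2}$. So \eqref{Fk} gives
\[
|Y_k(s)|\le C(1+|v|),\qquad|Y_k(s)-Y_k(s')|\le C(1+|v|)\,|s-s'|^{1/2}\qquad(a\in Q).
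\]
On $\Omega_R$, the first velocity moments of $f_0^k$ and $f_0^{k+1}$ are at most $CR$. Hence on $\Omega_R\cap\mathcal G_k$,
\[
|Z_k^J(s,y)-Z_k^J(s',y')|\le CRb^{-3}\big(|y-y'|+|s-s'|^{1/2}\big),
\]
and $|Z_k^J(s,y)|\le CRb^{-2}/|y|$ for $|y|\ge1$. Up to an error $\ell$, it is therefore enough to control $Z_k^J$ on a deterministic set of at most $(R/\ell)^C$ triples $(J,s,y)$. We round times upwards, which decreases $N$. A union bound in \eqref{bernstein}, with $x=R(k+1)/2$, ends the proof.
\end{proof}

\subsection{Main results}

\begin{theorem}[H\"older velocities]\label{thm:A}
Let $H\in(0,1)$, let $f_0$ be a rough multi-fluid datum, and put $C_1=2+3/\beta+3/(1-\gamma)$. There are $c,R_0>0$ such that the following holds. Let $R\ge R_0$, $\sigma\in\R$ and $T\in(0,\infty]$ satisfy
\[
|\sigma|\min(1,T)^{1/2}\le R^{-C_1-2}.
\]
Then, with probability at least $1-e^{-cR}$, the system \eqref{VP} has a unique admissible solution $f$ on $[0,T)$ with datum $f_0$, and this solution has the following properties.
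\begin{enumerate}
\item For $0<t<T$, the density $\rho_f(t)$ belongs to $C^\beta(\R^3)$ and
\[
\|\rho_f(t)\|_\infty\le R^{C_1}\,t^{-1/2}(1+t)^{-5/2}.
\]
If $T=\infty$, then $(1+t)^3\rho_f(t,(1+t)\,\cdot)$ converges uniformly as $t\to\infty$.
\item For $0<t<T$ and almost every $x$, the velocity distribution $f(t,x,\cdot)$ has no atoms.
\item The conclusion of Proposition \ref{prop:ws} holds on $[0,T)$.
\end{enumerate}
In particular, for every $\sigma$ there is almost surely a local solution. For small $|\sigma|$ the solution is global with probability at least $1-\exp(-c|\sigma|^{-1/(C_1+2)})$.
\end{theorem}

By (2), even a single cold fluid has infinitely many streams at almost every occupied point, at every positive time.

\begin{theorem}[Continuous velocities, arbitrary mass]\label{thm:B}
There is a random continuous field $\zeta:Q\to\R^3$, with $|\zeta|\le1$, that has the following property. Let $\bar f$ be a compactly supported nonnegative measure on $Q\times\R^3$ with $\rho_{\bar f}\le1$. Let $\sigma\in\R$ and $\varepsilon>0$, and let $f_0$ be the image of $\bar f$ under $(x,v)\mapsto(x,v+\varepsilon\zeta(x))$. Then, almost surely, \eqref{VP} has a unique admissible solution on $[0,\infty)$ with datum $f_0$.
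\end{theorem}

Taking $\bar f=\rho_0\,\delta_{v=\bar u}$, we see that the cold problem has a unique global admissible solution for a set of velocities that is prevalent in $C^0(Q)$, in the sense of \cite{HSY}.

\section{Proof of the main result}\label{sec:proofA}
We prove Theorem \ref{thm:A}. Take $A=R^{C_1}$. Since $S\le\min(1,T)$, condition \eqref{small} holds. By Lemma \ref{lem:decomp} and Proposition \ref{prop:mart}, the event
\[
\Omega^*=\Omega_R\setminus\bigcup_{k\ge0}(\mathcal G_k\cap\mathcal B_k)
\]
has probability at least $1-e^{-cR}$. We fix a point of $\Omega^*$; the rest of the proof is deterministic. A small constant $\eta\le1/8$ is chosen below, and $R_0$ is chosen after it. The constants $C$ do not depend on $\eta$ or $R$.

\medskip
\emph{\textbf{Step 1: Setting up the induction.}}
Let $n\ge0$ and assume $\mathcal G_k$ for all $k<n$. Then $\mathcal B_k$ fails for all $k<n$. We shall prove $\mathcal G_n$.

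Put $N_n(s)=\|\varrho_n(s)\|_{C^\beta}$. Let $S'\le S$ be the largest time such that
\begin{equation}\label{boot}
\int_0^{S'}\|F_n\|_{C^{1,\beta}}\dd s\le\eta,\qquad|\sigma|\int_0^{S'}N_n\dd s\le\frac\eta R .
\end{equation}
The first integrand is bounded because $K_{b_n}$ is smooth. As long as the first inequality holds, \eqref{crude} and \eqref{fine} give $N_n(s)\le C_{n,R}\,s^{-\beta}$. So both integrals are continuous in $S'$, and $S'>0$.

We claim that $N_n\le N$ on $(0,S']$. By \eqref{schauder} and \eqref{small}, the claim makes both left-hand sides of \eqref{boot} at most $CR^{-2}$. Both inequalities are then strict, so $S'=S$ and $\mathcal G_n$ holds.

To prove the claim, we work on $(0,S']$ and set $\bar N=\max(N,N_n)$. Then $|\sigma|\int_0^{S'}\bar N\le2\eta/R$. By \eqref{Fk} and \eqref{boot}, Proposition \ref{prop:level} applies to every level $k\le n$.

\medskip
\emph{\textbf{Step 2: Comparison of consecutive levels.}}
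Let $k<n$, and let $\delta_k(s)$ be the supremum of $|Y_{k+1}-Y_k|$ on $[0,s]\times\R^6$. For a dyadic cube $J$ of side at least $\ell_k$,
\[
K_{b_k}\star(\varrho^J_{k+1}-\varrho^J_k)=Z_k^J+K_{b_k}\star\big(Y_{k+1}\#-Y_k\#\big)(\mathbf 1_{a\in J}f_0^{k+1}).
\]
We bound the first term using that $\mathcal B_k$ fails. We bound the second by Lemma \ref{lem:onesided}, using $\varrho^J_{k+1}\le\bar N$. As long as $\delta_k\le b_k$, this gives
\begin{equation}\label{increment0}
\|K_{b_k}\star(\varrho^J_{k+1}-\varrho^J_k)\|_\infty\le C\bar N\,(k+1)(R\ell_k+\delta_k).
\end{equation}
By \eqref{schauder} and \eqref{bk}, $\|(K_{b_{k+1}}-K_{b_k})\star\varrho_{k+1}\|_\infty\le C\bar N\ell_k$ and $\|\nabla F_k\|_\infty\le C|\sigma|\bar N$. Taking $J=Q$ and using \eqref{Y}, we obtain
\[
\delta_k(s)\le C(k+1)\,|\sigma|\int_0^s\bar N\,(R\ell_k+\delta_k)\dd\tau .
\]
Gronwall's lemma gives
\begin{equation}\label{deltak}
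\delta_k\le R\ell_k\big(e^{C\eta(k+1)/R}-1\big)\le C\eta(k+1)e^{C\eta(k+1)}\ell_k\le\tfrac12\,\ell_k^{1-\beta/4},
\end{equation}
provided $\eta$ is small. So the condition $\delta_k\le b_k$ persists up to time $S'$, and \eqref{increment0} becomes
\begin{equation}\label{increment}
\|K_{b_k}\star(\varrho^J_{k+1}-\varrho^J_k)(s)\|_\infty\le CR\,\bar N(s)\,b_k .
\end{equation}

\medskip
\emph{\textbf{Step 3: H\"older estimate.}}
Fix $s\le S'$ and let $\lambda=s^{1/(1-H-\nu)}$. Consider a dyadic $h<\lambda$ and a dyadic cube $J$ of side at least $h^{1+3\beta}$. Define $i$ by $\ell_i\le h^{1+3\beta}<2\ell_i$, and put $j=\min(i,n)$. We write
\[
\Delta_h\varrho_n^J=\Delta_h\varrho_j^J+\sum_{j\le k<n}\Delta_h(\varrho^J_{k+1}-\varrho^J_k).
\]
Since $s\ge h^{1-H-\nu}$ and $\nu=5\beta$,
\[
sr_j\ge sr_i\ge c\,h^{1-H-\nu}h^{H+3\beta}=c\,h^{1-2\beta}.
\]
So \eqref{fine} bounds the first term by $C\bar N(h^{2\beta}+\eta h^\beta)$.

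The sum is empty unless $j=i$. In that case $b_k\le b_i\le h^{1+2\beta}$ for $k\ge j$, and the $b_k$ decay geometrically. By \eqref{LP} and \eqref{increment}, the sum is at most $CR\bar Nh^{2\beta}$. Altogether,
\begin{equation}\label{high}
h^{-\beta}\|\Delta_h\varrho_n^J(s)\|_\infty\le C\bar N(s)\,(Rh^\beta+\eta).
\end{equation}

Let $h_0=(\eta/R)^{1/\beta}\lambda$ and take $J=Q$. For $h\le h_0$, the right-hand side of \eqref{high} is at most $C\eta\bar N$. For $h>h_0$ we use \eqref{coarse} instead. Since $\Lambda\ge h_0$, it gives
\[
h^{-\beta}\|\Delta_h\varrho_n(s)\|_\infty\le Ch_0^{-\beta}(\Lambda/h_0)^3\le C_\eta\,R^{C_1-1}s^{-e},
\]
where, by \eqref{exponents},
\[
e=\frac{6\nu}{(1-H)^2-\nu^2}+\frac\beta{1-H-\nu}\le\frac12 .
\]
By \eqref{LP}, we conclude that
\[
N_n(s)\le C_\eta R^{-1}N(s)+C\eta\max\big(N(s),N_n(s)\big).
\]
We choose $\eta$ with $C\eta\le1/2$, and then $R_0\ge2C_\eta$. As $N_n(s)$ is finite, it follows that $N_n(s)\le N(s)$. This proves the claim of Step 1. Hence $\mathcal G_n$ holds for every $n$.

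\medskip
\emph{\textbf{Step 4: Passage to the limit.}}
By \eqref{deltak}, $Y_k$ converges uniformly on $[0,S]\times\R^6$ to a continuous map $Y$. So $\varrho_k(s)$ converges narrowly to $\varrho(s)=Y(s)\#f_0$, and $\|\varrho(s)\|_{C^\beta}\le N(s)$. By \eqref{schauder}, $F_k(s)\to\sigma K\star\varrho(s)$ locally uniformly, under the integrable bound $C|\sigma|N(s)$. Thus $Y$ solves \eqref{Y} with the exact field.

In the original variables, the image of $f_0$ under the characteristics is an admissible solution and obeys the bound in (1). It is unique by Proposition \ref{prop:uniq}. If $S=1$, then $\varrho(s)\to\varrho(1)$ narrowly as $s\to1$. These densities are bounded in $C^\beta$ and supported in a fixed ball, so the convergence is uniform. Property (3) holds because $|\sigma|\int_0^SN\le2R^{-2}\le\eta_*$.

\medskip
\emph{\textbf{Step 5: Absence of atoms.}}
Fix $s>0$. Let $J$ be a dyadic cube of small side $\ell$, and let $h_J=\ell^{1/(1+3\beta)}<\lambda$. We bound the blocks $h\le h_J$ by \eqref{high}, and the others using that $\varrho_n^J$ has mass at most $\ell^3$. Letting $n\to\infty$, we get
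\[
\big\|Y(s)\#(\mathbf 1_{a\in J}f_0)\big\|_\infty\le CRN(s)\,h_J^\beta+C\ell^3h_J^{-3}.
\]
This tends to zero with $\ell$, uniformly in $J$. So the conditional measures of $f_0$ given $Y(s)=y$ have no atoms, for almost every $y$. The phase-space flow is injective, which proves (2).

For the almost sure statement, fix $\sigma$ and let $R\to\infty$, with $T$ small accordingly. For the last statement, take $R=|\sigma|^{-1/(C_1+2)}$. \qed

\section{Global solutions of arbitrary mass}\label{sec:proofB}
We prove Theorem \ref{thm:B}. We use the theorem of Pfaffelmoser \cite{Pf} and Schaeffer \cite{Sch}; see also \cite{Rein}. Their bound on the velocity support depends on the datum only through its supremum and the radius of its support, which control its mass and energy. It gives the following statement.

\smallskip
\emph{For each $n\ge1$ there is $M_n\ge1$ with this property. If $|\sigma|\le n$ and $g_0\in C^1_c(B(0,n))$ satisfies $0\le g_0\le n$, then \eqref{VP} has a global classical solution $g$ with datum $g_0$, and $\|\rho_g(t)\|_\infty\le M_n$ for $t\le n$.}

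\smallskip
Choose dyadic numbers $h_n$, strictly decreasing to zero, with $M_n\le\log\log(1/h_n)$. Set $\psi(h)=n$ for $h_{n+1}<h\le h_n$.

\medskip
\emph{\textbf{Step 1: A deterministic criterion.}}
Let $f_0$ be a compactly supported measure of mass at most one such that
\begin{equation}\label{diffuse}
\sup_{z\in\R^6}f_0(B(z,h))=o\big(h^6\psi(h)\big)\qquad\text{as }h\to0\text{ through dyadic values}.
\end{equation}
We show that it generates a global admissible solution.

Fix $T$. Let $f^h$ be the classical solution whose datum is the mollification of $f_0$ at scale $h$. For small $h$, that datum is at most $\psi(h)$, so $\rho_{f^h}\le\log\log(1/h)$ on $[0,T]$. Index the characteristics of $f^h$ by their starting points $z+hw$, where $z$ is distributed by $f_0$ and $w$ by the mollifier. Let $\delta(t)$ be the largest distance between the positions of corresponding characteristics of $f^h$ and $f^{h/2}$. Applying Lemma \ref{lem:kernel} with $\delta+h$ in place of $\delta$, we get
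\[
\delta(t)\le C_Th+L^2\int_0^t(t-t')\,(\delta(t')+h)\dd t',\qquad L^2=C\log\tfrac1h\,\log\log\tfrac1h .
\]
So positions and velocities differ by at most $C_TLhe^{LT}\le h^{1/2}$ for small $h$.

The characteristics therefore converge uniformly, and their limit defines a curve of measures $f$ with $\mathcal W_\infty(f^h(t),f(t))\le Ch^{1/2}$. Taking $h\simeq r^2$, we obtain
\[
\rho_f(t)(B(x,r))\le\rho_{f^h}(t)(B(x,Cr))\le Cr^3\log\log\tfrac1r
\]
for small $r$. By Lemma \ref{lem:kernel}, the forces converge uniformly along the characteristics. So $f$ is an admissible solution with datum $f_0$. By Proposition \ref{prop:uniq} it is unique and does not depend on $T$.

\medskip
\emph{\textbf{Step 2: Construction of the random field.}}
Let $\chi_0(a)=\prod_{i=1}^3(1-|a_i|)_+$. Let $U_{k,j}$ be independent and uniform in the unit ball of $\R^3$. Set
\[
\zeta(a)=\sum_{k\ge1}2^{-k}\zeta_k(a),\qquad\zeta_k(a)=\sum_{j\in\mathbb Z^3}\chi_0(a/d_k-j)\,U_{k,j},\qquad d_k=(h_{16^{k+1}})^4 .
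\]
This field is continuous and $|\zeta|\le1$. At each point, one of the weights $\chi_0(a/d_k-j)$ is at least $1/8$. So the law of $\zeta_k(a)$ has a density bounded by a universal constant.

For a small dyadic $h$, let $k$ be the least index with $d_k\le h^4$. Then $h<h_{16^k}$, so $\psi(h)\ge16^k$. Fix $z\in\R^6$ and condition on all $\zeta_j$ with $j\ne k$. The conditional mean of $f_0(B(z,2h))$ is at most $C_\varepsilon8^kh^6$.

This mass is a sum over the cubes of the grid $d_k\mathbb Z^3$, and the terms are independent within each of eight parity classes. Each term is at most $d_k^3\le h^{12}$, and the sum of the upper bounds is at most $Ch^3$. By Hoeffding's inequality, the mass exceeds its mean by $h^6$ with probability at most $C\exp(-ch^{-3})$.

We take a union bound over $Ch^{-6}$ centers and apply the Borel--Cantelli lemma. Almost surely, for all small dyadic $h$,
\[
\sup_zf_0(B(z,h))\le C_\varepsilon8^kh^6\le C_\varepsilon2^{-k}h^6\psi(h).
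\]
Since $k\to\infty$ as $h\to0$, this is \eqref{diffuse}. \qed

\section{Appendix}
Fix $\sigma$ and $\gamma\in(0,1)$. Let $c^\gamma$ be the closure of the smooth vector fields in $C^\gamma(Q)$. Let $\mathcal K_n$ be the set of $u\in c^\gamma$ for which the datum $\mathbf 1_Q\,\delta_{v=u}$ has a solution with $\|\rho_f(t)\|_\infty\le nt^{-1/2}$ for $0<t\le1/n$.

\begin{proposition}\label{prop:meagre}
The set $\bigcup_n\mathcal K_n$ is prevalent and meagre in $c^\gamma$.
\end{proposition}
\begin{proof}
If data in $\mathcal K_n$ converge uniformly, then so do their characteristics, by Lemma \ref{lem:kernel} and Osgood's lemma. So $\mathcal K_n$ is closed.

Choose $H$ so that \eqref{exponents} gives this $\gamma$. Then $\xi\in c^\gamma$ almost surely, and Theorem \ref{thm:A} gives $\P(u+\xi\in\bigcup_n\mathcal K_n)=1$ for every $u\in c^\gamma$. This is prevalence.

It remains to show that $\mathcal K_n$ has empty interior. Let $u$ be smooth, let $a_0$ be the center of $Q$, and let $\ell=\tau^{2/(1-\gamma)}$ with $\tau$ small. Modify $u$ inside $B(a_0,2\ell)$ so that it equals $u(a_0)-(a-a_0)/\tau$ on $B(a_0,\ell)$. The modification has $C^\gamma$ norm $O(\ell^{1-\gamma}/\tau)=O(\tau)$.

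Suppose the new field belongs to $\mathcal K_n$. For $a\in B(a_0,\ell)$, let $D(t)=X(t,a)-X(t,a_0)$. As long as $|D|\le2\ell$, Lemma \ref{lem:kernel} gives $|\ddot D|\le C_nt^{-1/2}\ell\log(1/\ell)$. Since $D(0)+\tau\dot D(0)=0$, for small $\tau$ we get
\[
|D(\tau)|\le C_n\tau^{3/2}\ell\log(1/\ell)\le\tau\ell .
\]
Hence $\|\rho_f(\tau)\|_\infty\ge\tau^{-3}>n\tau^{-1/2}$, a contradiction.
\end{proof}

\end{document}
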